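\documentclass[10pt,reqno,oneside]{article}
\usepackage{amsmath,amsthm,mathtools,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\nn}{\mathsf n}
\newcommand{\ou}{\overline u}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\Gin}{\partial\Omega_{\rm in}}
\newcommand{\Gout}{\partial\Omega_{\rm out}}
\newcommand{\step}[1]{\medskip\noindent\texttt{Step #1.}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Chaos and strange attractors in the inflow-outflow problem}
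\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the long-time behavior of a planar incompressible fluid driven only through the boundary, where the normal velocity and the vorticity are prescribed and do not depend on time. We show that this problem can reproduce any finite-dimensional dissipative dynamics. For the Euler equations, given a vector field $X$ on $\R^n$, we find a domain and analytic boundary data for which every solution from an open set of initial data follows $X$, up to an arbitrarily small error, on every time window of a given rescaled length. In particular, the inviscid inflow-outflow problem can have positive topological entropy. For the Navier-Stokes equations we prove more. In every smooth bounded domain with $n$ holes there are polynomial boundary data producing an exponentially attracting invariant manifold of dimension $n$, on which the dynamics is $C^1$-close to~$X$. Hence three holes suffice for a uniformly hyperbolic strange attractor, with no body force.
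\end{abstract}

\noindent{\em Keywords:\/} Euler equations, Navier-Stokes equations, inflow-outflow problem, strange attractors, topological entropy

\section{Introduction}\label{sec_intro}

This paper concerns the Euler ($\nu=0$) and Navier-Stokes ($\nu>0$) equations
\begin{equation}\label{NS}
\begin{split}
u_t+(u\cdot\nabla)u-\nu\Delta u+\nabla p&=0,\\
\nabla\cdot u&=0
\end{split}
\end{equation}
in a smooth, bounded, connected domain $\Omega\subset\R^2$. We denote the outer boundary by $C_0$, the boundaries of the holes by $C_1,\dots,C_N$, and the outward normal by~$\nn$. Fluid crosses the boundary according to
\begin{equation}\label{BCn}
u\cdot\nn=\ou\cdot\nn\qquad\text{on }\p\Omega,
\end{equation}
where $\ou$ is a given divergence-free field. It enters through $\Gin\coloneqq\{\ou\cdot\nn<0\}$ and leaves through $\Gout\coloneqq\{\ou\cdot\nn>0\}$. For the vorticity $\omega=\p_1u_2-\p_2u_1$ we require
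\begin{equation}\label{BCw}
\omega=\eta\quad\text{on }\Gin\ \text{ if }\nu=0,\qquad\qquad \omega=\eta\quad\text{on }\p\Omega\ \text{ if }\nu>0 .
\end{equation}
For $\nu>0$ these are the classical boundary conditions of the vanishing viscosity method in the plane, see~\cite{Y1,B}. Throughout the paper, \emph{$\ou$ and $\eta$ do not depend on time.}

Most of the work on the inviscid problem addresses well-posedness; see Antontsev, Kazhikhov, and Monakhov~\cite{AKM}, Gie, Kelliher, and Mazzucato~\cite{GKM}, and, for weak solutions,~\cite{BS,NoS}. Kukavica, O\.za\'nski, and Sammartino~\cite{KOS} showed that \eqref{BCn} alone determines an analytic solution for a short time. Kukavica, O\.za\'nski, and Xu~\cite{KOX} showed that in Gevrey classes $\eta$ is a free datum, and that once it is prescribed the solution in a periodic channel remains Gevrey for all time. In finite regularity, global existence goes back to Yudovich.

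\begin{Theorem}[Global classical solutions \cite{Y1}]\label{T_Y}
Let $\nu=0$, let $\ou$ and $\eta$ be smooth, and assume that $\ou\cdot\nn$ does not vanish on~$\p\Omega$. Let $u_0$ be smooth and divergence-free, and assume that it satisfies \eqref{BCn}--\eqref{BCw}. Then \eqref{NS}--\eqref{BCw} has a unique global solution with $u(0)=u_0$ whose vorticity is Lipschitz on $\overline\Omega\times[0,T]$ for every $T>0$.
\end{Theorem}

The problem thus defines an autonomous dynamical system, and the next question is what its solutions do as $t\to\infty$. Since vorticity is washed out through $\Gout$, the system can be dissipative even when $\nu=0$. Stability of some steady flows was proved by Morgulis and Yudovich~\cite{MY} and, in three dimensions, by Guo and Wang~\cite{GW}. The computations of Govorukhin, Morgulis, and Vladimirov~\cite{GMV} also show trapped vortices and self-oscillations.

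For viscous fluids under steady driving, Ruelle and Takens~\cite{RT} proposed that the onset of turbulence is described by a strange attractor. A rigorous construction of such attractors for the Navier-Stokes system is one of the problems on Yudovich's list~\cite{Y2}. Time-periodic solutions have been obtained with computer assistance~\cite{AK,BBLV}. The closest results on chaos are those of Vakulenko~\cite{V}, for the Boussinesq system with spatially inhomogeneous sources, and of Torres de Lizaur~\cite{TL}, following Tao~\cite{T}, for the Euler equations on Riemannian manifolds of high dimension. We do not know of an earlier proof of chaos in the problem \eqref{NS}--\eqref{BCw}, or of a strange attractor for the autonomous planar Navier-Stokes equations. Here chaos refers to the evolution of the velocity field, not to the paths of fluid particles.

Our purpose is to show that every kind of finite-dimensional dynamics occurs in \eqref{NS}--\eqref{BCw}. We call $X\in C^1(\R^n;\R^n)$ \emph{dissipative} if $X(q)\cdot q<0$ for $|q|\geq1$, and we denote its flow by~$\Psi_s$. This puts no restriction on $X$ in a smaller ball. We write $B_R$ for the closed ball of radius $R$ about the origin. The dynamics will be carried by the circulations
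\[
\Gamma_j\coloneqq\int_{C_j}u\cdot\nn^\perp,\qquad j=1,\dots,N,\qquad\text{where }(a_1,a_2)^\perp\coloneqq(-a_2,a_1).
\]
By a \emph{potential flow} we mean the gradient of a harmonic function in $C^\infty(\overline\Omega)$.

\begin{Theorem}[Arbitrary dynamics in the inviscid problem]\label{T_E}
Let $\nu=0$, let $X$ be a dissipative field on $\R^n$, and let $\delta,T>0$. There exist
\begin{itemize}
\item a domain $\Omega$ bounded by circles,
\item a potential flow $\ou$, analytic on $\overline\Omega$, with $\Gout=C_0\cup\dots\cup C_n$ and $\Gin=C_{n+1}\cup\dots\cup C_N$,
\item an analytic function $\eta_0$ on $\Gin$ and numbers $\rho,\eps_0>0$,
\end{itemize}
with the following property. Let $\eta=\eps\eta_0$ with $0<\eps\leq\eps_0$, let $u$ be a solution given by Theorem~\ref{T_Y}, and set $q\coloneqq\rho^{-1}(\Gamma_1,\dots,\Gamma_n)$. If
\begin{equation}\label{basin}
|q(0)|\leq1,\qquad\max_{j>n}|\Gamma_j(0)|\leq\eps,\qquad\|\omega(0)\|_{L^\infty}\leq\eps(1+\|\eta_0\|_{L^\infty}),
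\end{equation}
then $|q(t)|\leq2$ and
\begin{equation}\label{track}
|q(t+s/\eps)-\Psi_s(q(t))|\leq\delta\qquad\text{for all }t\geq0,\ s\in[0,T].
\end{equation}
\end{Theorem}

The vector $q$ determines the whole velocity field up to an error $O(\eps)$ in $L^\infty$, see~\eqref{decomp}. In the viscous case the domain is arbitrary and the reduction to an ordinary differential equation is exact. As the phase space we take the affine space $\mathcal X$ of divergence-free fields in $H^{11/4}(\Omega)$ satisfying \eqref{BCn}--\eqref{BCw}.

\begin{Theorem}[Arbitrary dynamics in the viscous problem]\label{T_NS}
Let $\Omega$ be any smooth bounded domain with $n\geq1$ holes, let $X$ be a dissipative field on $\R^n$, and let $\delta>0$. There exist a polynomial potential flow $\ou$ and $\rho,\nu_0>0$ such that, for every $\nu\in(0,\nu_0]$, there is a polynomial $\eta_0$ with the following property. For $\eta=\eps\eta_0$ and all sufficiently small $\eps>0$, the system \eqref{NS}--\eqref{BCw} has a forward invariant $C^2$ manifold $\mathcal M\subset\mathcal X$ such that
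\begin{itemize}
\item[(i)] $q\coloneqq\Gamma/\rho$ maps $\mathcal M$ diffeomorphically onto the open unit ball of $\R^n$,
\item[(ii)] on $\mathcal M$ the system reads $\dot q=\eps X_\eps(q)$, where $X_\eps\in C^2$ and $\|X_\eps-X\|_{C^1(B_1)}\leq\delta$,
\item[(iii)] every solution starting in some open neighborhood of $\mathcal M$ in $\mathcal X$ converges exponentially to a solution in~$\mathcal M$.
\end{itemize}
\end{Theorem}

We record two consequences.

\begin{Corollary}[Strange attractors for the Navier-Stokes equations]\label{C_NS}
Let $\Omega$ have at least three holes, and let $\nu>0$. There exist polynomials $\ou$ and $\eta$ for which \eqref{NS}--\eqref{BCw} has a uniformly hyperbolic strange attractor. It attracts an open subset of $\mathcal X$, is topologically transitive, has dense periodic orbits and positive entropy, and carries an SRB measure with a positive Lyapunov exponent.
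\end{Corollary}

Indeed, the suspension of a Plykin attractor can be placed in a small solid torus in~$\R^3$ (see \cite{NRT,KH}). We add contracting directions if $n>3$, extend the result to a dissipative field $X$, and apply Theorem~\ref{T_NS}. Hyperbolic attractors persist under $C^1$-small perturbations~\cite{KH}, and the SRB measure is given by~\cite{BR}. Finally, the scaling $u\mapsto\lambda u(x,\lambda t)$ replaces $\nu$ by $\lambda\nu$. The same argument produces any other $C^1$-robust attractor in~$\R^n$.

\begin{Corollary}[Chaos for the Euler equations]\label{C_E}
Let $\nu=0$. There exist $\Omega$, $\ou$, $\eta$ as in Theorem~\ref{T_E}, numbers $c,\tau>0$, and a line segment of smooth initial data whose orbits remain in a compact subset of $C(\overline\Omega)$, such that the following holds. For every $k\geq1$, the segment contains $2^k$ data such that any two of the corresponding solutions satisfy
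\[
\max_{0\leq t\leq k\tau}\|u(t)-\widetilde u(t)\|_{L^\infty}\geq c .
\]
Thus the topological entropy is positive.
\end{Corollary}

The mechanism is as follows. When $\eta=0$, the irrotational flows satisfying \eqref{BCn} form a family of steady states parametrized by~$\Gamma$. Now send a weak, thin stream of vorticity towards a stagnation point. There it splits, and the two parts leave through different boundary components, changing the circulations around them. The proportion in which it splits depends on $\Gamma$ through a function of one variable, which we can choose freely by choosing~$\eta$. Many stagnation points together give an arbitrary vector field.

We note two limitations. For $\nu=0$ we prove the uniform estimate \eqref{track}, but not the existence of an invariant manifold. Also, we rely on the holes and on the condition \eqref{BCw}, so the channel of \cite{KOX} and no-slip walls are not covered.

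The strategy of realizing vector fields on slow manifolds comes from the work of Pol\'a\v cik~\cite{P} on parabolic equations, and is also used in~\cite{V}. The evolution law for the circulations is classical~\cite{Y1,BS}, and Runge's theorem is a familiar way of designing potential flows in control theory~\cite{GH}.

\section{Proofs of Theorems~\ref{T_E} and~\ref{T_NS}}\label{sec_main}

We prove the two theorems together, using several statements established in Sections~\ref{sec_prelim}--\ref{sec_slow}. Let $e_1,\dots,e_N$ be the standard basis of $\R^N$, set $e_0\coloneqq0$, and identify $\R^n$ with $\R^n\times\{0\}\subset\R^N$. The field $\ou$ is always a potential flow.

\step{1} We rewrite the problem in terms of $\omega$ and $\Gamma$.\smallskip

Let $Z_j=-\nabla^\perp w_j$, for $j=1,\dots,N$, be the curl-free and divergence-free fields which are tangent to $\p\Omega$ and have circulation vector~$e_j$. The functions $w_j$ are harmonic, and constant on each~$C_k$. Let $v[\omega]$ be the divergence-free field, tangent to $\p\Omega$, with $\curl v[\omega]=\omega$ and zero circulation on $C_1,\dots,C_N$. Then
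\begin{equation}\label{decomp}
u=U_\Gamma+v[\omega],\qquad U_\Gamma\coloneqq\ou+\sum_{j=1}^N\Gamma_jZ_j,\qquad\|v[\omega]\|_{W^{1,4}}\lesssim\|\omega\|_{L^\infty}.
\end{equation}
The momentum equation says that $u_t+\omega u^\perp-\nu\nabla^\perp\omega$ is a gradient, that is, its curl and its circulations vanish. Hence it is equivalent to
\begin{equation}\label{vort}
\omega_t+u\cdot\nabla\omega=\nu\Delta\omega,\qquad\dot\Gamma_j=\int_{C_j}(\nu\p_\nn\omega-\omega\,\ou\cdot\nn).
\end{equation}
When $\eta$ is small, $\Gamma$ moves slowly and $\omega$ is almost passive. We therefore define a vector field $F^\nu[\eta]$ on $\R^N$, linear in $\eta$, by
\begin{equation}\label{Fdef}
F^\nu_j[\eta](\Gamma)\coloneqq\int_{C_j}(\nu\p_\nn\theta-\theta\,\ou\cdot\nn),\qquad\text{where}\quad U_\Gamma\cdot\nabla\theta=\nu\Delta\theta .
\end{equation}
For $\nu>0$ we require $\theta=\eta$ on $\p\Omega$. For $\nu=0$, the function $\theta$ equals the entry value of $\eta$ along each trajectory of $U_\Gamma$ that comes from $\Gin$, and it vanishes elsewhere.

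\step{2} We compute the field $F^0$ produced by one stagnation point.\smallskip

A \emph{switch} of $\ou$ consists of a nondegenerate zero $x_*\in\Omega$ (necessarily a saddle), one of its stable separatrices, and both unstable separatrices. We require that each of these three curves reaches $\p\Omega$, transversally at its first contact, and that the unstable ones end on two different components $C_k$ and~$C_l$. We call $d\coloneqq\pm(e_k-e_l)$ the \emph{direction} of the switch, and the starting point of the stable separatrix its \emph{foot}. By the stable manifold theorem and transversality, a switch persists, with the same boundary components, under perturbations of $\ou$ that are $C^1$-small near the three curves.

Near the foot we parametrize $\p\Omega$ by the flux $\lambda$ of $\ou$, counted from the foot. In Section~\ref{sec_switch} we prove the following.

\begin{Proposition}\label{P_switch}
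Let a switch have its foot on $C_a$. There is a smooth function $\lambda_*$, defined near $\Gamma=0$, with
\begin{equation}\label{threshold}
\lambda_*(\Gamma)=\sum_{j=1}^N\bigl(w_j(x_*)-w_j|_{C_a}\bigr)\Gamma_j+O(|\Gamma|^2),
\end{equation}
such that the following holds for one choice of the sign of~$d$. If $\eta=\Phi'(\lambda)$, where $\Phi$ is smooth and supported in a sufficiently small neighborhood of $0$, then
\begin{equation}\label{ridge}
F^0[\eta](\Gamma)=\Phi(\lambda_*(\Gamma))\,d
\end{equation}
for $\Gamma$ in a neighborhood of $0$ that does not depend on~$\Phi$.
\end{Proposition}

\step{3} We find flows with many switches.\smallskip

We say that $\ou$ has \emph{$K$ switches per direction} if there are a basis $d_1,\dots,d_n$ of $\R^n$ and $nK$ switches with distinct saddles, $K$ of which have direction $d_j$ for each~$j$. The next statement is also proved in Section~\ref{sec_switch}.

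\begin{Proposition}\label{P_many}
Let $n,K\geq1$.
\begin{itemize}
\item[(a)] There exist $\Omega$ and $\ou$ as in the first two items of Theorem~\ref{T_E} such that $\ou$ has $K$ switches per direction.
\item[(b)] In every smooth bounded domain with $n$ holes there is a polynomial potential flow with $K$ switches per direction.
\end{itemize}
\end{Proposition}

\step{4} Given $\delta'>0$, we find $\rho>0$ and a smooth $\eta_*$ such that
\begin{equation}\label{realize}
\bigl\|\rho^{-1}F^0[\eta_*](\rho\,\cdot)-X\bigr\|_{C^1(B_3)}<\delta',\qquad B_3\subset\R^n .
\end{equation}

Choose a polynomial field $P$ with $\|P-X\|_{C^1(B_3)}<\delta'$. Let $m$ be its degree, and let $K$ be the dimension of the space $\mathcal P_m$ of polynomials of degree at most $m$ on~$\R^n$. We take $\ou$ from Proposition~\ref{P_many}(a) for Theorem~\ref{T_E}, and from (b) for Theorem~\ref{T_NS}. Let $x_{ji}$, $i=1,\dots,K$, be the saddles of the switches with direction $d_j$, and let $C_{a(j,i)}$ contain the corresponding feet.

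We claim that there are points $x_{ji}'$, arbitrarily close to $x_{ji}$, such that for each $j$ no nonzero element of $\mathcal P_m$ vanishes at all of the $K$ vectors
\[
\ell_{ji}\coloneqq\bigl(w_k(x'_{ji})-w_k|_{C_{a(j,i)}}\bigr)_{k=1}^n .
\]
We choose the points one at a time. If a nonzero $Q\in\mathcal P_m$ vanishes at the vectors chosen so far, then Lemma~\ref{L_alg} lets us pick the next point so that $Q(\ell_{ji})\neq0$. Each choice lowers the dimension of the space of such $Q$ by one, and the claim follows.

The complex velocity $\ou_1-i\ou_2$ is holomorphic, and it is small at the points~$x_{ji}'$. We subtract from it its Lagrange interpolation polynomial at these points. This is an arbitrarily small perturbation of $\ou$ by a polynomial potential flow. It preserves the properties in Proposition~\ref{P_many} and moves the saddles to~$x'_{ji}$. From now on $\ou$ denotes the perturbed flow.

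By Lemma~\ref{L_ridge}, there are $f_{ji}\in C_c^\infty(\R)$ such that $P(q)=\sum_{j,i}f_{ji}(\ell_{ji}\cdot q)\,d_j$ on~$B_3$. At the switch $(j,i)$ we take $\Phi(\lambda)=\pm\rho f_{ji}(\lambda/\rho)$, with the sign dictated by \eqref{ridge}, and we let $\eta_*$ be the sum of the resulting data. For small $\rho$, Proposition~\ref{P_switch} applies, and \eqref{threshold} gives $\lambda_*(\rho q)/\rho\to\ell_{ji}\cdot q$ in $C^1(B_3)$ as $\rho\to0$. This proves \eqref{realize} for all small~$\rho$. Since each summand of $\eta_*$ is the $\lambda$-derivative of a compactly supported function, we also have
\begin{equation}\label{mean}
\int_{C_j}\eta_*\,\ou\cdot\nn=0\qquad\text{for all }j.
\end{equation}

\step{5} We conclude the proof of Theorem~\ref{T_E}.\smallskip

We use the following averaging result, proved in Section~\ref{sec_avg}.

\begin{Proposition}\label{P_avg}
Let $\nu=0$, and assume that $\ou\cdot\nn$ does not vanish on $\p\Omega$. Let $u^k$ be solutions with Lipschitz vorticity on bounded time intervals, corresponding to $\eta=\eps_k\eta_0$, where $\eps_k\to0$. Assume that $\eps_k^{-1}\|\omega^k\|_{L^\infty}$ and $\Gamma^k(0)$ are bounded. Then a subsequence of the curves $s\mapsto\Gamma^k(s/\eps_k)$ converges uniformly on $[0,T]$ to a Lipschitz curve satisfying $\Gamma'=F^0[\eta_0](\Gamma)$ for almost every~$s$.
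\end{Proposition}

Decreasing $\delta$, we may assume that $\delta<1$ and $\Psi_T(B_1)\subset B_{1-\delta}$. Let $L$ be the Lipschitz constant of $X$ on $B_3$, and apply Step~4 with $\delta'$ such that $4\delta'T\ee^{LT}\leq\delta$. Note that $|F^0[\eta]|\lesssim\|\eta\|_{L^\infty}$, uniformly in~$\Gamma$. Approximating $\eta_*$ uniformly by a trigonometric polynomial on each circle of $\Gin$, and adjusting its constant term, we obtain an analytic $\eta_0$ which satisfies \eqref{mean} for $j>n$, and
\begin{equation}\label{realize0}
|\rho^{-1}F^0[\eta_0](\rho q)-X(q)|\leq2\delta',\qquad q\in B_3 .
\end{equation}
By \eqref{vort}, the circulations $\Gamma_j$ with $j>n$ are then conserved. Since $\omega$ is transported, the last two bounds in \eqref{basin} hold for all times.

We claim that, for small $\eps$, the estimate \eqref{track} holds for every such solution at every $t$ with $|q(t)|\leq2$. Otherwise we take counterexamples with $\eps_k\to0$, translate $t$ to $0$, and apply Proposition~\ref{P_avg}. The limit has the form $\Gamma(s)=\rho q(s)\in\R^n$, with $q(0)\in B_2$ and $\max_{[0,T]}|q(s)-\Psi_s(q(0))|\geq\delta$. By \eqref{realize0}, $|q'-X(q)|\leq2\delta'$ as long as $q\in B_3$. As $\Psi_s(q(0))\in B_2$, Gronwall's inequality gives $|q(s)-\Psi_s(q(0))|\leq\delta/2$ on $[0,T]$, a contradiction.

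By the claim and induction, $q(kT/\eps)\in B_1$ for every integer $k\geq0$, and $|q(t)|\leq1+\delta$ at the intermediate times. Hence the claim applies at all $t\geq0$, and Theorem~\ref{T_E} follows.

\step{6} We pass from $F^0$ to $F^\nu$.\smallskip

The vorticity has an internal layer along the unstable separatrices and a boundary layer at the outflow. Nevertheless, the fluxes converge together with their derivatives, as we show in Section~\ref{sec_visc}.

\begin{Proposition}\label{P_visc}
For every switch there are an arc $I$ around its foot and a ball $B\subset\R^N$ around $0$ such that $F^\nu[\eta]\to F^0[\eta]$ in $C^1(B)$ as $\nu\to0$, for every $\eta\in C_c^\infty(I)$.
\end{Proposition}

\step{7} We conclude the proof of Theorem~\ref{T_NS}.\smallskip

Now $N=n$. In Section~\ref{sec_slow} we construct the slow manifold.

\begin{Proposition}\label{P_slow}
Let $\nu,\rho>0$, let $\eta_0$ be smooth, and let $\eta=\eps\eta_0$ with $\eps>0$ small. There are a $C^2$ family $u_\eps(\Gamma)\in\mathcal X$ of fields with circulations $\Gamma\in B_{3\rho}$, and a $C^2$ vector field $F_\eps$ with
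\[
\|F_\eps-F^\nu[\eta_0]\|_{C^1(B_{3\rho})}\lesssim\eps,
\]
such that $u_\eps(\Gamma(t))$ solves \eqref{NS}--\eqref{BCw} whenever $\dot\Gamma=\eps F_\eps(\Gamma)$. If $F_\eps(\Gamma)\cdot\Gamma<0$ for $|\Gamma|=\rho$, then $\mathcal M\coloneqq\{u_\eps(\Gamma)\colon|\Gamma|<\rho\}$ is forward invariant and satisfies (iii) in Theorem~\ref{T_NS}.
\end{Proposition}

We may assume that $X(q)\cdot q<-\delta$ for $|q|=1$. Apply Step~4 with $\delta'=\delta/2$ and with $\rho$ so small that Proposition~\ref{P_visc} applies on $B_{3\rho}$ to each summand of~$\eta_*$. Then there is $\nu_0>0$ such that \eqref{realize} holds with $F^\nu$ in place of $F^0$ for $0<\nu\leq\nu_0$. For fixed $\nu$, the map $\eta\mapsto F^\nu[\eta]$ is continuous from $C^3(\p\Omega)$ to $C^1(B_{3\rho})$, by elliptic regularity. We may therefore replace $\eta_*$ by the restriction $\eta_0$ of a polynomial. Theorem~\ref{T_NS} now follows from Proposition~\ref{P_slow}, with $X_\eps(q)\coloneqq\rho^{-1}F_\eps(\rho q)$.

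\bigskip

It remains to prove the five propositions and Corollary~\ref{C_E}. Section~\ref{sec_prelim} collects auxiliary facts, and Section~\ref{sec_switch} is devoted to switches. We treat the inviscid averaging in Section~\ref{sec_avg}, the limit $\nu\to0$ of the fluxes in Section~\ref{sec_visc}, and the slow manifold in Section~\ref{sec_slow}. Corollary~\ref{C_E} is proved in Section~\ref{sec_entropy}.

\section{Preliminaries}\label{sec_prelim}

The first lemma explains why the two coordinates of a saddle give access to all polynomials in $N$ variables.

\begin{Lemma}[Algebraic independence]\label{L_alg}
If $Q$ is a polynomial on $\R^N$ and $Q(w_1,\dots,w_N)$ vanishes on a disc in $\Omega$, then $Q=0$.
\end{Lemma}

\begin{proof}
On the disc write $w=(w_1,\dots,w_N)=\operatorname{Re}f$, with $f$ holomorphic. The map $f$ can be continued along every path in~$\Omega$. Since $Z_j$ has circulation vector $e_j$, continuation around the $k$-th hole adds $\pm ie_k$ to~$f$. The function
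\[
Q\Bigl(\tfrac12\bigl(f(z)+\overline{f(z')}\bigr)\Bigr)
\]
is holomorphic in $z$, antiholomorphic in $z'$, and zero for $z=z'$. Hence it vanishes identically. Fixing $z'$ and continuing in $z$ along loops based at $z'$, we obtain $Q(w(z')+i\beta/2)=0$ for all $\beta\in\mathbb Z^N$. Thus $Q=0$.
\end{proof}

The second lemma is a standard fact about ridge functions~\cite{VK}.

\begin{Lemma}[Ridge functions]\label{L_ridge}
If no nonzero element of $\mathcal P_m$ vanishes at all of $\ell_1,\dots,\ell_K\in\R^n$, then every element of $\mathcal P_m$ has the form $\sum_if_i(\ell_i\cdot q)$, where the $f_i$ are polynomials in one variable.
\end{Lemma}

\begin{proof}
Let $k\leq m$. Every linear functional on the homogeneous polynomials of degree $k$ has the form $Q(\p)$, with $Q$ homogeneous of degree $k$, and $Q(\p)(\ell\cdot q)^k=k!\,Q(\ell)$. Hence only the zero functional annihilates all the powers $(\ell_i\cdot q)^k$.
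\end{proof}

We also use the following special case of the graph transform theorem for maps in Banach spaces; see \cite{NiS} and~\cite{HPS}.

\begin{Lemma}[Attracting graphs]\label{L_graph}
There is $\mu>0$ with the following property. Let $D$ be a closed ball about $0$ in a Banach space, and let $S=(S_1,S_2)\colon\R^n\times D\to\R^n\times\frac34D$ be a $C^3$ map of $(\Gamma,z)$. Assume that $S_1-\Gamma$ and the derivatives of $S$ of orders one to three are bounded, and that
\[
\|\p_\Gamma S_1-\mathrm{Id}\|+\|\p_zS_1\|+\|\p_\Gamma S_2\|\leq\mu,\qquad\|\p_zS_2\|\leq\tfrac12 .
\]
Then there is $H\in C^2(\R^n;D)$, with $\|\p_\Gamma H\|\leq1$, whose graph is mapped by $S$ onto itself and contains every point that has an infinite backward orbit. Moreover, for every $(\Gamma,z)$ there is a point $y$ of the graph such that
\begin{equation}\label{phase}
\|S^k(\Gamma,z)-S^k(y)\|\lesssim(3/4)^k\|z-H(\Gamma)\|,\qquad k\geq0 .
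\end{equation}
\end{Lemma}

Finally, we note that the circulations in Theorem~\ref{T_Y} depend continuously on the initial data. If $\widetilde\omega$ and $\widetilde\Gamma$ denote the differences between two solutions with the same boundary data, then \eqref{decomp}--\eqref{vort} give
\begin{equation}\label{cont}
\begin{split}
\frac{\mathrm d}{\mathrm dt}\|\widetilde\omega\|_{L^2}^2+\int_{\Gout}\widetilde\omega^2\,\ou\cdot\nn&\leq C\|\nabla\omega\|_{L^\infty}\bigl(\|\widetilde\omega\|_{L^2}^2+|\widetilde\Gamma|^2\bigr),\\
\frac{\mathrm d}{\mathrm dt}|\widetilde\Gamma|^2&\leq\int_{\Gout}\widetilde\omega^2\,\ou\cdot\nn+C|\widetilde\Gamma|^2,
\end{split}
\end{equation}
where $\omega$ is the vorticity of either solution. We add the two lines and apply Gronwall's inequality.

\section{Switches}\label{sec_switch}

We first introduce coordinates adapted to a switch, which are also used in Section~\ref{sec_visc}. Let $\Sigma$ be the union of $x_*$ and its three separatrices, and let $\OO$ be a thin, simply connected, relatively open neighborhood of $\Sigma$ in~$\overline\Omega$. For small $\Gamma$, the field $U=U_\Gamma$ has exactly one zero $x_\Gamma$ in~$\overline\OO$. Let $W=\phi+i\psi$ be the holomorphic primitive of $U_1-iU_2$ with $W(x_\Gamma)=0$, so that
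\[
U=\nabla\phi=-\nabla^\perp\psi .
\]
For $\Gamma=0$, the function $W$ is real on $\Sigma$ and strictly monotone along each separatrix. Hence, if $\OO$ is thin and $\Gamma$ is small, the double zero $x_\Gamma$ is the only zero of $W$ in~$\overline\OO$. We can thus write $2W=\zeta^2$, where $\zeta=\xi_1+i\xi_2$ is holomorphic, is smooth in $(x,\Gamma)$ up to the boundary, and satisfies $\zeta'\neq0$. Then
\begin{equation}\label{model}
\psi=\xi_1\xi_2,\qquad U\cdot\nabla\xi_1=|\zeta'|^2\xi_1,\qquad U\cdot\nabla\xi_2=-|\zeta'|^2\xi_2 .
\end{equation}
We choose the sign of $\zeta$ so that $\xi_2>0$ at the foot. For a suitable $b>0$, the set $\OO\cap\p\Omega$ consists of an inflow arc, on which $|\xi_1|<b/2$ and $\xi_2>b$, and two outflow arcs, on which $\pm\xi_1>2b$. The field $U$ is transversal to all three. We denote by $C_\pm$ the components containing the outflow arcs, and by $e_\pm$ the corresponding vectors~$e_k$.

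The function
\begin{equation}\label{Vdef}
V\coloneqq\psi^2\ee^{-\phi}+\max\{-\xi_2,0\}^3
\end{equation}
is of class $C^2$, and \eqref{model} gives
\begin{equation}\label{lyap}
U\cdot\nabla V=-|U|^2\psi^2\ee^{-\phi}-3|\zeta'|^2\max\{-\xi_2,0\}^3<0\qquad\text{wherever }V>0 .
\end{equation}
For $\Gamma=0$, the zero set of $V$ in $\overline\OO$ is~$\Sigma$. We fix $r>0$ so small that $\{V\leq3r\}$ is a compact subset of $\OO$ for all small~$\Gamma$. Finally, we fix an arc $I$ around the foot, so short that, for all small $\Gamma$, the values taken by $\psi$ on $I$ are also taken on both outflow arcs and satisfy $\psi^2\sup_\OO\ee^{-\phi}<r$.

\begin{proof}[Proof of Proposition~\ref{P_switch}]
Let $\psi_0$ denote $\psi$ for $\Gamma=0$, and orient the flux parameter so that $\lambda=\psi_0$ on the inflow arc. With $w_\Gamma\coloneqq\sum_j\Gamma_jw_j$, we have $\psi=\psi_0+w_\Gamma-(\psi_0+w_\Gamma)(x_\Gamma)$. Hence $\psi=\lambda-\lambda_*(\Gamma)$ on the inflow arc, where
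\[
\lambda_*(\Gamma)\coloneqq(\psi_0+w_\Gamma)(x_\Gamma)-w_\Gamma|_{C_a}.
\]
Since $\psi_0$ vanishes to second order at $x_*$ and $x_\Gamma-x_*=O(|\Gamma|)$, this gives~\eqref{threshold}.

Let $\eta\in C_c^\infty(I)$, and write $\eta=G(\psi)$ on the inflow arc. A trajectory starting from $I$ stays in $\{V<r\}$, by~\eqref{lyap}. By \eqref{model}, it leaves through $C_+$ if $\psi>0$, and through $C_-$ if $\psi<0$. The transported function in \eqref{Fdef} is therefore
\begin{equation}\label{theta0}
\theta_0=G(\psi)\mathbf 1_{\{\xi_2>0\}}\quad\text{in }\OO,\qquad\theta_0=0\quad\text{outside }\{V<r\}.
\end{equation}
On each of the three arcs, the measure $|\ou\cdot\nn|$ times arc length equals $|\mathrm d\psi|$. If $\eta=\Phi'(\lambda)$, the inflow arc thus contributes nothing to \eqref{Fdef}, and
\[
F^0[\eta](\Gamma)=-e_+\int_{\lambda_*}^\infty\Phi'-e_-\int_{-\infty}^{\lambda_*}\Phi'=\Phi(\lambda_*(\Gamma))\,(e_+-e_-).\qedhere
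\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P_many}(a)]
Set $\alpha_j\coloneqq2\pi j/(n+1)$ for $j=0,\dots,n$. From the annulus $\{1<|z|<K+1\}$ remove small equal discs centered at the points $k\ee^{i\alpha_j}$, for $k=2,\dots,K$, and at the points $\frac32\ee^{i(\alpha_j+\alpha_1/2)}$. We call the latter $n+1$ discs sinks. Each ray $\{\arg z=\alpha_j\}$ meets the resulting domain $\Omega'$ in $K$ segments, and each sector between consecutive rays contains one sink.

Let $\varphi$ be harmonic in $\Omega'$, equal to $1$ on the boundaries of the sinks, and equal to $0$ on the other circles. It is analytic up to the boundary. By Hopf's lemma, $\nabla\varphi$ points strictly out of $\Omega'$ at the sinks and strictly into $\Omega'$ on the other circles. By reflection symmetry, it is tangent to the rays. Since $\varphi$ vanishes at both ends of each segment, its maximum on the segment is a zero of~$\nabla\varphi$. This gives $(n+1)K$ zeros.

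A zero of the holomorphic function $\p_z\varphi$ of order $k$ has index $-k$ as a zero of $\nabla\varphi$, and the Euler characteristic of $\Omega'$ is $-(n+1)K$. By the Poincar\'e-Hopf theorem, the zeros found above are nondegenerate and there are no others. The stable manifold of each zero is its segment, and its unstable separatrices enter the two adjacent sectors. They cannot cross a ray, and they cannot converge to a zero, because all the stable manifolds lie on the rays. As they are gradient trajectories, they end on the sinks of these sectors. Thus any two consecutive sinks are joined by $K$ switches.

Finally, apply the map $z\mapsto1/(z-z_0)$, where $z_0$ is the center of a sink. It sends $\Omega'$ to a domain $\Omega$ bounded by circles, with this sink as the outer boundary, and it preserves harmonic functions and their gradient trajectories. Numbering the sinks consecutively as $C_0,\dots,C_n$, we obtain the directions $d_j=e_j-e_{j-1}$.
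\end{proof}

\begin{proof}[Proof of Proposition~\ref{P_many}(b)]
Fix $j\geq1$, and consider the rightmost of the highest points of~$C_j$. Near it, $C_j$ is a graph over the $x_1$ axis with the fluid above, and no other part of $C_j$ lies above this graph. The slope of the graph is nonzero on an open set accumulating at that point. By Sard's theorem, we can choose a nearby point of nonzero slope such that the vertical line through it is transversal to~$\p\Omega$. Follow this line upwards until it first meets $\p\Omega$, say on~$C_{j'}$. The components are at a positive distance from each other, so if the starting point is close enough to the top of $C_j$, then $C_{j'}$ reaches strictly higher than~$C_j$. Ordering the holes by height, we see that the vectors $d_j\coloneqq e_j-e_{j'}$ form a basis of~$\R^n$.

Small horizontal shifts give $K$ such segments for each $j$, all lying on different lines. On each segment choose a point $x_*$ slightly above its lower end. As the slope of $C_j$ is nonzero, one of the horizontal rays from $x_*$ meets $C_j$ transversally after a short distance. Let $\Sigma$ be the union of this short segment and the vertical one. If the points $x_*$ are low enough, the $nK$ sets $\Sigma$ are disjoint. Each is a switch of the linear flow with complex velocity $-(z-x_*)$.

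The sets $\Sigma$ have disjoint compact neighborhoods in $\mathbb C$ whose union has connected complement. By Runge's theorem, a single polynomial approximates each of the functions $-(z-x_*)$ uniformly on the corresponding neighborhood, and hence in $C^1$ near~$\Sigma$. We take it as $\ou_1-i\ou_2$. Since switches persist, the proof is complete.
\end{proof}

\section{Averaging in the inviscid problem}\label{sec_avg}

In this section we prove Proposition~\ref{P_avg}. We regard all functions as functions of the slow time $s=\eps_kt$, and set $\theta^k\coloneqq\omega^k/\eps_k$. Then \eqref{vort} becomes
\begin{equation}\label{slow}
\eps_k\p_s\theta^k+\dv(\theta^ku^k)=0,\qquad\p_s\Gamma_j^k=-\int_{C_j}\theta^k\,\ou\cdot\nn .
\end{equation}
The functions $\theta^k$ are uniformly bounded, so the curves $\Gamma^k$ are uniformly Lipschitz. Along a subsequence, $\Gamma^k\to\Gamma$ uniformly, $\theta^k$ converges weakly-$*$ to some $\theta\in L^\infty(\Omega\times(0,T))$, and its trace converges weakly-$*$ to some $\theta^{\rm b}\in L^\infty(\p\Omega\times(0,T))$, with $\theta^{\rm b}=\eta_0$ on~$\Gin$. By \eqref{decomp}, $u^k\to U_{\Gamma(s)}$ uniformly. We test \eqref{slow} with products of functions of $s$ and functions of $x$ from a countable dense subset of $C^1(\overline\Omega)$. This shows that, for almost every~$s$,
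\begin{equation}\label{limit}
\int_\Omega\theta\,U_{\Gamma(s)}\cdot\nabla g=\int_{\p\Omega}\theta^{\rm b}g\,\ou\cdot\nn\quad\text{for all }g\in C^1(\overline\Omega),\qquad\Gamma_j'=-\int_{C_j}\theta^{\rm b}\,\ou\cdot\nn .
\end{equation}

Fix such an~$s$. Let $A_{\rm in}\subset\Gin$ be the set of points whose trajectories under $U_{\Gamma(s)}$ reach $\Gout$, and let $A_{\rm out}$ be the set of their exit points. By transversality, these sets are open, and the exit map $A_{\rm in}\to A_{\rm out}$ is a diffeomorphism. By incompressibility, it preserves the flux measure $|\ou\cdot\nn|$. The trajectories from $\Gin\setminus A_{\rm in}$ sweep out, in time $t$, a subset of $\Omega$ of area $t\int_{\Gin\setminus A_{\rm in}}|\ou\cdot\nn|$. Since $t$ is arbitrary, $A_{\rm in}$ has full measure in~$\Gin$. Reversing the time, we see that $A_{\rm out}$ has full measure in~$\Gout$.

Given $g\in C_c^\infty(A_{\rm out})$, extend it as a constant along the trajectories ending in $A_{\rm out}$, and by zero elsewhere. The extension is smooth on $\overline\Omega$, and the left-hand side of the first identity in \eqref{limit} vanishes for it. Therefore, at almost every point of $\Gout$, the function $\theta^{\rm b}$ equals the value of $\eta_0$ at the corresponding entry point. The second identity in \eqref{limit} now reads $\Gamma'=F^0[\eta_0](\Gamma)$, as required.

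\section{Convergence of the viscous fluxes}\label{sec_visc}

Here we prove Proposition~\ref{P_visc}, using the notation of Section~\ref{sec_switch}. The estimates are uniform for $\Gamma$ in a small ball~$B$. Those in Steps~1--4 are also uniform for $\eta\in C_c^\infty(I)$ bounded in~$C^1$.

Fix $j$, let $\theta$ be as in \eqref{Fdef} with $\nu>0$, and let $h$ solve the adjoint problem
\[
\nu\Delta h+U\cdot\nabla h=0,\qquad h=1\text{ on }C_j,\qquad h=0\text{ on }\p\Omega\setminus C_j .
\]
Both functions are smooth in $(x,\Gamma)$. Set
\[
\BB(f,g)\coloneqq\int_\Omega(\nu\nabla f-fU)\cdot\nabla g .
\]
The equations say that $\BB(\theta,g)=0$ and $\BB(f,h)=0$ for $f,g\in H^1_0$. Moreover,
\begin{equation}\label{FB}
F_j^\nu[\eta]=\BB(\theta,g)=\BB(f,h)\qquad\text{whenever }f=\eta\text{ and }g=h\text{ on }\p\Omega .
\end{equation}
By the maximum principle, $\theta$ and $h$ are bounded independently of~$\nu$. We test each equation with the difference between its solution and a fixed extension of the boundary data, and get
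\begin{equation}\label{energy}
\nu\int_\Omega\bigl(|\nabla\theta|^2+|\nabla h|^2\bigr)\lesssim1 .
\end{equation}
The main point is that the two terms in \eqref{energy} concentrate in different places. We divide $\Omega$ into
\[
D_0\coloneqq\{V\leq2r,\ |\xi_1|\leq b\},\qquad D_\pm\coloneqq\{V\leq2r,\ \pm\xi_1\geq b\},\qquad D_\infty\coloneqq\Omega\setminus\{V\leq2r\}.
\]

\step{1} We show that $\|\theta\|^2_{H^1(D_\infty)}\lesssim\nu$.\smallskip

Let $\chi\coloneqq\min\{1,(V/r-1)_+\}$ in $\OO$, and $\chi\coloneqq1$ elsewhere. Then $\chi\theta\in H^1_0$, and testing with $\chi^2\theta$ gives
\begin{equation}\label{cacc}
\nu\int|\nabla(\chi\theta)|^2=\int\theta^2\bigl(\nu|\nabla\chi|^2+\chi\,U\cdot\nabla\chi\bigr).
\end{equation}
On $\{0<\chi<1\}$ we have $|\nabla\chi|\leq C$ and, by \eqref{lyap}, $U\cdot\nabla\chi\leq-c$. The last integrand is thus at most $C\nu$, and it is nonpositive outside $\{0<\chi<C\nu\}$. This set has measure $O(\nu)$, since $\nabla V\neq0$ on $\{r\leq V\leq2r\}$. The claim follows from the Poincar\'e inequality.

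\step{2} We show that $\nu\int_{D_0}|\nabla\theta|^2+\int_{D_0}|\theta-\theta_0|\to0$.\smallskip

We regularize \eqref{theta0} by setting $\theta_1\coloneqq\theta_0\min\{1,\xi_2/\sqrt\nu\}$. This function is Lipschitz and differs from $\theta_0$ on a set of measure $O(\sqrt\nu)$. By \eqref{model},
\begin{equation}\label{theta1}
\int|U\cdot\nabla\theta_1|+\nu\int|\nabla\theta_1|^2\lesssim\sqrt\nu .
\end{equation}
Let $\kappa\coloneqq\ee^{-\phi}\kappa_1(V)\kappa_2(|\xi_1|)$, where $\kappa_1$ decreases smoothly from $1$ to $0$ on $[2r,3r]$, and $\kappa_2$ does so on $[b,2b]$. Since $|\xi_1|$ increases along the flow,
\begin{equation}\label{weight}
-U\cdot\nabla\kappa\geq\kappa|U|^2-C\mathbf 1_{D_\infty}.
\end{equation}
The support of $\kappa$ meets $\p\Omega$ only in the inflow arc, where $y\coloneqq\theta-\theta_1$ vanishes for small~$\nu$. Testing the equation for $\theta$ with $\kappa y$, we obtain
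\[
\nu\int\kappa|\nabla\theta|^2-\frac12\int y^2\,U\cdot\nabla\kappa=\nu\int\kappa\nabla\theta\cdot\nabla\theta_1-\nu\int y\nabla\theta\cdot\nabla\kappa-\int\kappa y\,U\cdot\nabla\theta_1 .
\]
The right-hand side is $O(\nu^{1/4})$, by \eqref{energy} and~\eqref{theta1}. Since $y=\theta$ on $D_\infty$, Step~1 and \eqref{weight} yield
\[
\nu\int\kappa|\nabla\theta|^2+\int\kappa|U|^2y^2\lesssim\nu^{1/4}.
\]
The claim follows, as $y$ is bounded and $|U|\gtrsim|x-x_\Gamma|$ in~$\OO$.

\step{3} We show that
\begin{equation}\label{cross}
\nu\int_\Omega|\nabla\theta|\,|\nabla h|\to0 .
\end{equation}

On $D_0\cup D_\infty$ this follows from Steps~1 and~2 and~\eqref{energy}. For $D_\pm$, let $\chi_\pm\coloneqq\kappa_3(\pm\xi_1)\kappa_4(\psi)$. Here $\kappa_3$ increases from $0$ to $1$ on $[b/2,b]$, while $\kappa_4\geq0$ equals $1$ near $0$ and has such a small support that $\chi_\pm$ is compactly supported in~$\OO$. This choice does not involve $r$, so we may assume that $r$ was fixed small enough to have $\chi_\pm=1$ on~$D_\pm$. By \eqref{model}, $U\cdot\nabla\chi_\pm\geq0$. The support of $\chi_\pm$ meets $\p\Omega$ only in $C_\pm$, where $h$ equals a constant~$h_\pm$. As in \eqref{cacc}, with $U$ replaced by $-U$, we get
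\[
\nu\int|\nabla(\chi_\pm(h-h_\pm))|^2=\int(h-h_\pm)^2\bigl(\nu|\nabla\chi_\pm|^2-\chi_\pm U\cdot\nabla\chi_\pm\bigr)\leq C\nu .
\]
Together with \eqref{energy}, this proves~\eqref{cross}.

\step{4} We show that $F^\nu[\eta]\to F^0[\eta]$ uniformly on $B$.\smallskip

Fix a smooth function $g$, independent of $\nu$ and $\Gamma$, which equals $h$ on $\p\Omega$ and is constant on neighborhoods of $D_+$ and~$D_-$. Since $\dv(\theta_0U)=0$, we have $F_j^0[\eta]=-\int\theta_0\,U\cdot\nabla g$. By \eqref{FB},
\[
F_j^\nu[\eta]-F_j^0[\eta]=\nu\int_\Omega\nabla\theta\cdot\nabla g-\int_{D_0\cup D_\infty}(\theta-\theta_0)\,U\cdot\nabla g,
\]
and this tends to zero by \eqref{energy} and Steps~1 and~2.

\step{5} We show that the derivatives converge.\smallskip

The idea is that, near $\Sigma$, a change of $\Gamma$ amounts to a change of variables. Let a dot denote $\p/\p\Gamma_k$ in this step. Since $\dot\theta,\dot h\in H_0^1$, differentiating $F_j^\nu[\eta]=\BB(\theta,h)$ gives
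\begin{equation}\label{dF}
\dot F_j^\nu[\eta]=-\int\theta\,Z_k\cdot\nabla h .
\end{equation}
In $\OO$ we have $Z_k=-\nabla^\perp\dot\psi$. For a vector field $Y$, write $Yf\coloneqq Y\cdot\nabla f$. Define $Y$ in $\OO$ by $Y\xi_1=\dot\xi_1$ and $Y\xi_2=\dot\xi_2$, so that $Y\psi=\dot\psi$. The latter identity is preserved if we add a multiple of $U$ to~$Y$. Since $U$ is transversal to the three arcs, we can in this way make $Y$ tangent to~$\p\Omega$. After a cutoff, we obtain a field $Y$ which is smooth in $(x,\Gamma)$, independent of $\nu$, supported in $\OO$, tangent to $\p\Omega$, and such that $Y\psi=\dot\psi$ on $\{V\leq2r\}$.

The divergence-free field $\widetilde Z\coloneqq Z_k+\nabla^\perp(Y\psi)$ vanishes on $\{V<2r\}$, and so $\theta\widetilde Z=0$ on~$\p\Omega$. With $\{f,g\}\coloneqq\nabla^\perp f\cdot\nabla g$, we deduce from \eqref{dF} and Step~1 that
\begin{equation}\label{dF2}
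\dot F_j^\nu[\eta]=\int\theta\{Y\psi,h\}+\int h\,\widetilde Z\cdot\nabla\theta=\int\theta\{Y\psi,h\}+O(\sqrt\nu).
\end{equation}
Next, we have the pointwise identities
\begin{align*}
\dv\bigl(\theta\{\psi,h\}Y\bigr)&=(Y\theta)\{\psi,h\}+\theta\{Y\psi,h\}+\theta\{\psi,Yh\},\\
\dv\bigl((\nabla\theta\cdot\nabla h)Y\bigr)&=\nabla(Y\theta)\cdot\nabla h+\nabla\theta\cdot\nabla(Yh)-\nabla\theta\cdot M\nabla h,
\end{align*}
where $M\coloneqq\nabla Y+(\nabla Y)^T-(\dv Y)\mathrm{Id}$. The left-hand sides integrate to zero, because $Y$ is tangent to~$\p\Omega$. We add $\nu$ times the second identity to the first and use $\{\psi,g\}=-U\cdot\nabla g$, obtaining
\[
\int\theta\{Y\psi,h\}=-\BB(Y\theta,h)-\BB(\theta,Yh)+\nu\int\nabla\theta\cdot M\nabla h .
\]
On $\p\Omega$ we have $Yh=0$ and $Y\theta=Y\eta$. Hence the second term on the right vanishes, and the first equals $-F_j^\nu[Y\eta]$, by~\eqref{FB}. The third tends to zero by~\eqref{cross}. The functions $Y\eta$ form a $C^1$-bounded family in $C_c^\infty(I)$, so \eqref{dF2} and Step~4 give
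\[
\dot F_j^\nu[\eta]\to-F_j^0[Y\eta]\qquad\text{uniformly on }B .
\]
Thus $F^\nu[\eta]$ converges in $C^1(B)$, and its limit is $F^0[\eta]$ by Step~4.

\section{The slow manifold}\label{sec_slow}

In this section we prove Proposition~\ref{P_slow}. The viscosity is fixed, and the constants may depend on it. Let $\theta=\theta(\Gamma)$ be the solution in \eqref{Fdef} with boundary data $\eta_0$, and write $F\coloneqq F^\nu[\eta_0]$. We set
\[
\sigma\coloneqq\sqrt\eps,\qquad\omega=\sigma^2\theta(\Gamma)+\sigma z,\qquad z\in E\coloneqq H^{7/4}(\Omega)\cap H^1_0(\Omega).
\]
By \eqref{decomp}, $(\Gamma,z)\in\R^n\times E$ are smooth coordinates on~$\mathcal X$. The system \eqref{vort} becomes
\begin{equation}\label{fastslow}
\begin{split}
\dot\Gamma&=\sigma^2F(\Gamma)+\sigma Jz,\\
\dot z&=L_\Gamma z-\sigma\,v[z+\sigma\theta]\cdot\nabla(z+\sigma\theta)-\sigma^2\,\p_\Gamma\theta\cdot\bigl(\sigma F(\Gamma)+Jz\bigr),
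\end{split}
\end{equation}
where $L_\Gamma\coloneqq\nu\Delta-U_\Gamma\cdot\nabla$ with the Dirichlet condition, and $(Jz)_j\coloneqq\nu\int_{C_j}\p_\nn z$. The operator $J$ is bounded on~$E$. On the right-hand sides of \eqref{fastslow} we replace $\Gamma$ by $\pi(\Gamma)$, where $\pi\in C_c^\infty(\R^n;\R^n)$ is the identity on~$B_{4\rho}$.

The space $E$ is the domain of the power $7/8$ of the Dirichlet Laplacian. Apart from $\nu\Delta z$, the right-hand side of \eqref{fastslow} is a smooth map of $(\Gamma,z,\sigma)$ into $\R^n\times L^2$, with derivatives bounded for bounded $z$ and~$\sigma$. Hence \eqref{fastslow} generates a local semiflow that depends smoothly on the data and on $\sigma$, see \cite[Chapter~3]{H}.

Since $\int zL_\Gamma z=-\nu\int|\nabla z|^2$, the semigroup $\ee^{tL_\Gamma}$ decays exponentially in~$L^2$. By parabolic smoothing, there is $t_0>0$ such that $\|\ee^{t_0L_{\pi(\Gamma)}}\|_{E\to E}\leq1/4$ for all~$\Gamma$. Let $S$ be the time-$t_0$ map of~\eqref{fastslow}. For $\sigma=0$, it is
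\[
(\Gamma,z)\mapsto(\Gamma,\ee^{t_0L_{\pi(\Gamma)}}z).
\]
For small $\sigma$, it is defined on $\R^n\times\{\|z\|_E\leq1\}$ and differs from this map by $O(\sigma)$ in~$C^3$. Moreover, at $z=0$ the right-hand side of the second equation in \eqref{fastslow} is $O(\sigma^3)$, together with its $\Gamma$-derivatives. Gronwall's inequality, applied to this equation and to its linearization, gives
\begin{equation}\label{zsmall}
\|z(t)\|_E+\|\p_{\Gamma(0)}z(t)\|_E\lesssim\sigma^3+\|z(0)\|_E,\qquad t\in[0,t_0].
\end{equation}
Therefore Lemma~\ref{L_graph} applies, for small $\sigma$, on a small ball $D\subset E$ independent of~$\sigma$. It provides a function $H$ such that
\[
H\bigl(S_1(\Gamma,H(\Gamma))\bigr)=S_2(\Gamma,H(\Gamma)),
\]
where $\Gamma\mapsto S_1(\Gamma,H(\Gamma))$ is onto. This identity and \eqref{zsmall} give $\sup\|H\|\leq\frac12\sup\|H\|+C\sigma^3$, so that $H=O(\sigma^3)$. Differentiating the identity and using \eqref{zsmall} again, we get
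\[
(1-C\sigma)\sup\|\p_\Gamma H\|\leq\tfrac12\sup\|\p_\Gamma H\|+C\sigma^3 .
\]
Hence $\|H\|_{C^1}\lesssim\sigma^3$.

The graph of $H$ is invariant under the semiflow. Indeed, each of its points has an infinite backward $S$-orbit in the graph. Advance this orbit by a time $t\in[0,t_0]$. The result is a backward $S$-orbit, which lies in $\R^n\times D$ by \eqref{zsmall}, and hence lies in the graph. On the graph we have $\dot\Gamma=\eps F_\eps(\Gamma)$, where
\[
F_\eps\coloneqq F+\sigma^{-1}JH=F+O(\eps)\qquad\text{in }C^1(B_{3\rho}).
\]
We let $u_\eps(\Gamma)$ be the velocity field with coordinates $(\Gamma,H(\Gamma))$.

If $F_\eps$ points inwards on $\{|\Gamma|=\rho\}$, then $\mathcal M$ is forward invariant. For initial data sufficiently close to a point of $\mathcal M$, the point $y$ in \eqref{phase} belongs to~$\mathcal M$. By \eqref{phase} and the Lipschitz continuity of the semiflow on $[0,t_0]$, the solution converges exponentially to the solution starting from $y$, and it stays in the region $|\Gamma|<2\rho$. There $\pi(\Gamma)=\Gamma$, so it solves the original system. This completes the proof.

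\section{Positive entropy}\label{sec_entropy}

Finally, we prove Corollary~\ref{C_E}. We use a vector field which iterates the map $f(a)\coloneqq\cos(4\pi a)$. Let $\gamma$ be a smooth bounded function that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. For $q=(a,b,y)\in\R\times\R\times\mathbb C$, define $X$ by
\begin{align*}
a'&=A\gamma(-\operatorname{Im}y)\,(b-a)-(|a|-2)_+^2\,a,\\
b'&=A\gamma(\operatorname{Im}y)\,(f(a)-b)-(|b|-2)_+^2\,b,\\
y'&=(1-|y|^2)\,y+2\pi i\,y .
\end{align*}
Start from $|a|,|b|\leq2$ and $y=1$. During the first half of the period, $a$ is constant and $b$ relaxes to~$f(a)$. During the second half, $b$ is constant and $a$ relaxes to~$b$. We fix $A$ so large that the first two components of $\Psi_1(a,b,1)$ are within $1/8$ of~$f(a)$.

We have $X(q)\cdot q<0$ for large $|q|$, so Theorem~\ref{T_E} applies after a dilation of $q$, which only changes $\rho$ and the radii of the balls. We use it with $T=2$ and a small~$\delta$, and we measure time in units of~$1/\eps$. The constants $C$ below depend only on~$X$. Fix a smooth initial vorticity which equals $\eta$ on $\Gin$ and satisfies~\eqref{basin}. Consider the segment of initial data with this vorticity, with $\Gamma_j=0$ for $j>4$, and with
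\[
q(0)=(a_0,0,1),\qquad a_0\in[-1,1].
\]
By \eqref{decomp}, the solutions are bounded in $W^{1,4}$, so they remain in a compact subset of~$C(\overline\Omega)$. By \eqref{cont}, $q$ depends continuously on $a_0$, locally uniformly in time.

Since the circle $|y|=1$ is exponentially attracting, \eqref{track} gives $\bigl||y|-1\bigr|\leq C\delta$ for all times. Let $2\pi\vartheta$ be the continuous argument of $y$ with $\vartheta(0)=0$. Then $|\vartheta(t+s)-\vartheta(t)-s|\leq C\delta$ for $s\in[0,2]$. The piecewise linear interpolant of $\vartheta$ at the integer times has slopes $1+O(\delta)$ and lies within $C\delta$ of~$\vartheta$. Let $t_k$ be the time at which this interpolant equals~$k$. Then $t_k$ depends continuously on $a_0$, and
\[
|t_{k+1}-t_k-1|+|y(t_k)-1|\leq C\delta .
\]
Set $a_k\coloneqq a(t_k)$ and $b_k\coloneqq b(t_k)$. By \eqref{track}, $|q(t_{k+1})-\Psi_1(a_k,b_k,1)|\leq C\delta$. For small $\delta$, it follows by induction that $|a_k|,|b_k|\leq2$ and
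\begin{equation}\label{iterate}
|a_{k+1}-f(a_k)|\leq1/4 .
\end{equation}

Let $I_+\coloneqq[1/4,1/2]$ and $I_-\coloneqq-I_+$. At the endpoints of each of these intervals, $f$ takes the values $-1$ and~$1$. Suppose that the continuous function $a_0\mapsto a_k$ maps some closed interval onto $I_+$ or~$I_-$. By \eqref{iterate}, the range of $a_{k+1}$ on that interval contains $[-3/4,3/4]$. Hence there are closed subintervals which $a_{k+1}$ maps onto $I_+$ and onto $I_-$, respectively. By induction, for every choice of signs $\varsigma_1,\dots,\varsigma_k$, there is $a_0$ such that $a_i\in I_{\varsigma_i}$ for $i=1,\dots,k$.

Suppose that two of these $2^k$ solutions satisfy $|q-\widetilde q|\leq\delta$ on $[0,2k]$. Then $|\vartheta-\widetilde\vartheta|\leq C\delta$ on this interval, and so $|t_i-\widetilde t_i|\leq C\delta$ for $i\leq k$. By \eqref{track}, $|a_i-\widetilde a_i|\leq C\delta<1/2$, so the two sequences of signs coincide. Thus any two different solutions from this family have circulations that differ by at least $\rho\delta$ at some time in $[0,2k]$. Since $|\Gamma-\widetilde\Gamma|\leq|\p\Omega|\,\|u-\widetilde u\|_{L^\infty}$, Corollary~\ref{C_E} follows with $\tau=2/\eps$ and $c=\rho\delta/|\p\Omega|$.

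\end{document}
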